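\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\BP}{{\bf P}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cU}{{\cal U}}
\newcommand{\e}{\epsilon}
\newcommand{\pt}{{\rm pt}}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\newcommand{\pf}{\noindent{\it Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\re}{Re}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
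\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Example}{Example}[section]
\newtheorem{Definition}{Definition}[section]

\begin{document}

\begin{center}
\Large
{\bf Mirror Symmetry for Twisted Schoen 3-folds\\
and the Gross--Pavanelli Conjecture}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\bf Abstract}
\end{center}
\begin{quote}
{\footnotesize We prove the Mirror Symmetry Conjecture in genus zero, in all degrees and all K\"ahler parameters, for an infinite series of 3-folds obtained by regluing the two halves of a quotient of Schoen's Calabi-Yau 3-fold. The first member is the Gross--Popescu 3-fold fibered by $(1,8)$-polarized abelian surfaces. For it we obtain the mirror conjecture of Gross and Pavanelli as an identity between periods and Gromov--Witten invariants. All but finitely many members are simply connected complex 3-folds with trivial canonical bundle which are not K\"ahler, and their periods count rational curves in symplectic 6-manifolds. The proof identifies the symplectic sum formula with a gluing problem for meromorphic modular forms.}
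\end{quote}

\section{Introduction}

Schoen's Calabi-Yau 3-fold \cite{Sch} degenerates to a union of two 3-folds meeting in an abelian surface. Each of them is the product of a rational elliptic surface and an elliptic curve. If such 3-folds, or free quotients of them, are glued along the 4-torus in another way, one obtains new 6-manifolds with $c_1=0$, which we call {\em twisted Schoen 3-folds}. Our aim is to prove genus zero mirror symmetry for an infinite series of them.

In \cite{HSS}, Hosono, Saito and Stienstra compared the two prepotentials of Schoen's 3-fold in degree one over the base $\BP^1$. Their conjectures were settled by Zagier \cite{Za}, by Bryan and Leung \cite{BL}, and by the mirror theorem for toric complete intersections \cite{Gi}. Other Calabi-Yau 3-folds fibered by abelian surfaces do not come with such a toric description. A basic example is the 3-fold $V=V^1_{8,w}$ of Gross and Popescu \cite{GPo}. It is a small resolution of an intersection of four quadrics with 64 nodes, and $\Z_8\times\Z_8$ acts on it freely. Gross and Pavanelli conjectured that the mirror of $V$ is $V/\Z_8$, and that the mirror of $V/\Z_8$ is $V/(\Z_8\times\Z_8)$ (\cite{GPa}, \cite[Conjecture 1.1]{HT}). Hosono and Takagi \cite{HT} gave strong evidence for this by computing Picard-Fuchs equations and the curve counts which they predict. Here we calculate the genus zero Gromov--Witten invariants themselves, by a method which does not need a K\"ahler structure.

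The proof has three steps.
\begin{itemize}
\item We cut the symplectic manifold along a fiber. The A-model prepotential is then the critical value of a function of two sequences of $2\times2$ matrices.
\item We express the relative invariants of the Hesse pencil which enter this function, for arbitrary orders of tangency, by meromorphic modular forms of weight 3.
\item We construct the mirror as a family of complex 2-tori over a smoothing of a nodal rational curve. The Laurent coefficients of its period matrix at the node form the critical point of the first step, and its periods are Eichler integrals.
\end{itemize}

To state the result, let $m,n$ be integers prime to 3 and put $\nu=9-mn$. In Section~\ref{s:twisted} we define a closed symplectic 6-manifold $M=M_{m,n}$ with $c_1=0$, $\pi_1=\Z/\nu$, $b_2=2$ and $b_3=6$, and a basis $J,F$ of $H^2(M,\Q)$. Its A-model prepotential is
\begin{equation}\label{eq:Psi}
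\Psi(\tau,s)=\frac16\int_M(\tau J+sF)^3+\sum_{\beta\neq0}N_\beta\, e^{(\tau J+sF)\cdot\beta},
\end{equation}
where $N_\beta$ is the genus zero Gromov--Witten invariant. We put $p=e^s$.

\begin{Theorem}\label{t:main}
Let $\re\tau_*<0$. There is a family of simply connected compact complex 3-folds $W=W_{m,n}$ with $b_2=2$, $b_3=6$ and with nowhere vanishing holomorphic 3-forms $\Omega$, parametrized by the points $(\tau,p)$ near $(\tau_*,0)$ with $p\neq0$, which has the following properties.
\begin{enumerate}
\item The series $\Psi$ converges there, and the periods of $\Omega$ over a basis of $H_3(W,\Q)$ are
\[
(2\pi i)^3,\quad (2\pi i)^2\tau,\quad (2\pi i)^2s,\quad 2\pi i\,\Psi_\tau,\quad 2\pi i\,\Psi_s,\quad 2\Psi-\tau\Psi_\tau-s\Psi_s .
\]
The first cycle is a 3-torus whose integral class is primitive.
\item For $a,b,c\in\{\tau,s\}$ we have, with a fixed sign,
\[
\int_W\Omega\wedge\partial_a\partial_b\partial_c\Omega=\pm(2\pi i)^3\,\partial_a\partial_b\partial_c\Psi .
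\]
\end{enumerate}
\end{Theorem}

We say that a family is {\em mirror} to a symplectic manifold if 1 and 2 hold for the prepotential of that manifold. The normalization in 2 distinguishes a manifold from its finite covers. We shall see that $W_{1,1}$ is the Gross--Popescu 3-fold, and this gives their mirror conjecture in genus zero.

\begin{Theorem}[Gross--Pavanelli conjecture]\label{t:GP}
The families $V$ and $V/(\Z_8\times\Z_8)$ are mirror to $V/\Z_8$. For suitable subgroups $\Z_8$, the family $V/\Z_8$ is mirror to $V$, respectively to $V/(\Z_8\times\Z_8)$.
\end{Theorem}

The other members of the series show that mirror symmetry with instanton corrections extends beyond K\"ahler geometry.

\begin{Corollary}\label{c:nonK}
The 3-fold $W_{m,n}$ is projective if $0<mn<9$, and is not K\"ahler otherwise. The $W_{m,1}$ have infinitely many homotopy types. The periods of $W_{m,n}$ also compute the prepotential $|\nu|\Psi$ of the simply connected symplectic manifold $\widetilde M_{m,n}$, the universal cover of $M_{m,n}$, which has $b_2=2$ and $b_3=6$.
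\end{Corollary}

We treat genus zero only, and we match the lattices over $\Q$, not over $\Z$.

The plan of the paper is the following. Section~\ref{s:twisted} defines $M$, and Section~\ref{s:forms} prepares the modular forms. In Section~\ref{s:A} we calculate the A-model prepotential and state our result on relative invariants, which is proved in Section~\ref{s:rel}. The family $W$ is constructed in Section~\ref{s:W} and its periods are calculated in Section~\ref{s:B}. Section~\ref{s:GP} proves Theorem~\ref{t:GP}. A hypergeometric calculation is left to the Appendix.

\medskip
Several earlier works are related to ours. Mirror symmetry between non-K\"ahler symplectic and complex manifolds was proposed in \cite{STY,CKT}, and versions without instantons are studied in \cite{LTY,Po}. Akhmedov \cite{Ak} constructed symplectic Calabi-Yau 6-manifolds by sums along a 4-torus, and Hashimoto and Sano \cite{HS} constructed non-K\"ahler Calabi-Yau 3-folds by regluing a normal crossing variety. The principle that the mirror of such a degeneration is glued from the mirrors of its halves is due to Doran, Harder and Thompson \cite{DHT}; see \cite{DKY} for toric complete intersections. Our series $\vartheta_l$ are versions with insertions of the theta functions of a smooth pair (cf.\ \cite{GRZ}). Modularity in all genera for Schoen's own 3-fold was proved by Oberdieck and Pixton \cite{OP}.

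\section{Twisted Schoen 3-folds}\label{s:twisted}

Let $S\subset\BP^2\times\BP^1$ be the Hesse pencil
\[
X_0^3+X_1^3+X_2^3=\alpha X_0X_1X_2 ,
\]
with hyperplane class $H$ and fiber class $F$. Let $E$ be a smooth fiber. The group $G=(\Z/3)^2$ acts on $S$, on each smooth fiber by the translations of order 3. It permutes the nine exceptional curves transitively. Hence $H^2(S,\Q)^G$ has the basis $F$, $\bar H=H-F/6$, with $\bar H^2=F^2=0$ and $\bar H\cdot F=3$.

A {\em Hesse splitting} of a lattice $\Lambda$ of rank 4 is a pair of oriented primitive sublattices $P,P'$ of rank 2 with $\Lambda/(P\oplus P')\simeq G$. The projections identify $G$ with the 3-torsion of $P_\R/P$ and of $E'=P'_\R/P'$. We identify $P_\R/P$ with $E$ and put
\[
Y=(S\times E')/G .
\]
For any complex structure on $E'$ this is a smooth projective 3-fold fibered over $\BP^1$. Its fiber $T=(E\times E')/G=\Lambda_\R/\Lambda$ is an anticanonical divisor.

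\begin{Lemma}\label{l:top}
Let $(P_i,P_i')$, $i=1,2$, be Hesse splittings with $P_1\cap P_2=P_1'\cap P_2'=0$, and let $X$ be the fiber sum of $Y_1$ and $Y_2$ along $T$. Then $\pi_1(X)=\Lambda/(P_1+P_2)$ and $e(X)=0$. Restriction to $T$ identifies $H^2(X,\Q)/\Q F$ with the space of alternating forms on $\Lambda_\Q$ for which $P_i\perp P_i'$ $(i=1,2)$, and $F\neq0$.
\end{Lemma}

\pf Since $S\setminus E$ is simply connected, $\pi_1(Y\setminus T)=\Lambda/P$ and the meridian of $T$ is trivial in it. Van Kampen's theorem gives $\pi_1(X)$, and the factor $E'$ gives $e(X)=0$.

By the Gysin sequence, $H^2(S\setminus E,\Q)^G\simeq H^2(E\times S^1,\Q)$. Hence $H^1$ and $H^2$ of $Y\setminus T$ inject into the cohomology of $T\times S^1$, with images
\[
P^\perp\quad\mbox{and}\quad \wedge^2P^\perp\oplus\wedge^2P'^\perp\oplus (P'^\perp\wedge d\theta),
\]
where $\perp$ denotes the annihilator in $\Lambda^*_\Q$. Now apply the Mayer-Vietoris sequence, in which $F$ is the coboundary of $d\theta$. \qed

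Let $N=\Z^2$ and
\[
v_1=(1,0),\quad v_1'=(m,3),\qquad v_2=(0,1),\quad v_2'=(3,n).
\]
Let $e_i\in\End(N_\Q)$ be the projection onto $v_i$ along $v_i'$. Then $\tr e_1e_2=mn/9$. The four lines are distinct, so only scalars commute with both $e_i$. Three times the dual basis of $v_i,v_i'$ consists of the primitive vectors
\[
v_1^*=(3,-m),\quad v_1'^*=(0,1),\qquad v_2^*=(-n,3),\quad v_2'^*=(1,0).
\]
Hence $P_i=\Z v_i\oplus\Z v_i^*$, $P_i'=\Z v_i'\oplus\Z v_i'^*$ are Hesse splittings of $\Lambda=N\oplus N^*$.

For $Z\in\End(N_\C)$ let $\omega_Z$ be the alternating form on $\Lambda$ for which $N$ and $N^*$ are isotropic and $\omega_Z(v,v^*)=v^*(Zv)$. With $T$ oriented by $\omega_1$ we have
\begin{equation}\label{eq:pair}
(Z,Z'):=\int_T\omega_Z\wedge\omega_{Z'}=\tr Z\tr Z'-\tr ZZ' .
\end{equation}
The class $H+F+3[\pt_{E'}]$ on $Y_i$ is K\"ahler and restricts to $[\omega_1]$. After a Moser isotopy its K\"ahler form restricts to $\omega_1$.

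\begin{Definition}{\rm $M=M_{m,n}$ is the symplectic sum \cite{Go} of $Y_1$ and $Y_2$ along $(T,\omega_1)$.}
\end{Definition}

The logarithmic volume forms of $(Y_i,T)$ agree up to homotopy on the neck, because the linear complex structures compatible with $\omega_1$ form a contractible set. So $c_1(M)=0$. The only forms allowed in Lemma~\ref{l:top} are the multiples of $\omega_1$. Thus $\pi_1(M)=\Z/\nu$, $b_2=2$ and $b_3=6$. The classes $\bar H+3[\pt_{E'}]$ on $Y_1$ and $Y_2$ glue to a class $J$, and
\[
\frac16\int_M(\tau J+sF)^3=s\tau^2 .
\]

Since $\nu$ is prime to 3, the Hesse splittings restrict to Hesse splittings of $P_1+P_2$, and the corresponding fiber sum is $\widetilde M$. It has the same Betti numbers as $M$. Stable maps of genus zero lift to covers, so its prepotential is $|\nu|\Psi$.

\section{Modular forms for the Hesse pencil}\label{s:forms}

We write modular forms as functions of $x$, which is $2\pi i$ times the usual variable. Thus $\re x<0$, $\eta(x)=e^{x/24}\prod(1-e^{kx})$, and the automorphy factor of $\gamma\in SL_2(\Z)$ is $j(x)=cx/2\pi i+d$. A prime on a function denotes its derivative.

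The base of the Hesse pencil is the modular curve $X(3)$. Its Hodge bundle $\lambda$ has degree 1, and $\lambda^2=K(\mbox{cusps})$. We recall that
\begin{equation}\label{eq:hesse}
\sum_{k\ge0}\frac{(1+3H)_{3k}}{(1+H)_k^3}\,u^{k+H}\equiv\varpi_0(u)(1+xH)\pmod{H^2},\qquad u=\alpha^{-3},
\end{equation}
and that $\varpi=\varpi_0/\alpha$ is the form of weight 1 vanishing at the cusp $\alpha=\infty$. We use two standard facts.
\begin{itemize}
\item Forms of weight $-1$ and cusp forms of weight 3 are sections of line bundles of degree $-1$. So in each of these weights there is exactly one meromorphic form with a prescribed principal part at a point $\tau$ and no other pole.
\item (Bol's lemma.) If $h$ has weight $-1$, then $h''$ is a cusp form of weight 3.
\end{itemize}

Put $\e=x-\tau$. The cusp form of weight 3 with principal part $1/\e$ is
\[
\phi_\tau(x)=\frac{\varpi(x)}{\varpi(\tau)}\,\frac{\alpha'(x)}{\alpha(x)-\alpha(\tau)}=\frac1\e+\kappa_0(\tau)+\kappa_1(\tau)\e+\cdots .
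\]
It has weight $-1$ in $\tau$. By uniqueness, $\phi_{\gamma\tau}(\gamma x)=j(x)^3j(\tau)^{-1}\phi_\tau(x)$ for all $\gamma\in SL_2(\Z)$. The cusp form $\varpi^2\alpha'$ of weight 4 is a multiple of $\eta^8$, so
\begin{equation}\label{eq:kappa}
\kappa_0=\tfrac12(\log\varpi^2\alpha')'=(\log\eta^4)'.
\end{equation}
We define $z_\tau(x)$ and $\cE_\tau(x)$ by
\[
d\log z_\tau=\phi_\tau\,dx,\qquad z_\tau=\tfrac13\eta(\tau)^4\e+O(\e^2),\qquad \cE_\tau=\int_\tau^x\log z_\tau\,dx .
\]

\begin{Lemma}\label{l:eich}
\begin{enumerate}
\item $\partial_\tau^2\cE_\tau(x)=-\phi_x(\tau)$.
\item For $\gamma\in SL_2(\Z)$, the limit of $j\cE_\tau'-j'\cE_\tau$ as $\gamma x\to-\infty$ is of the form $r_0\pi i+r_1\tau$ with $r_0,r_1\in\Q$.
\end{enumerate}
\end{Lemma}

\pf 1. The second $x$-derivatives of the two sides are cusp forms of weight 3 with principal part $2/\e^3$, so they agree. By (\ref{eq:kappa}) both sides are $1/\e-\kappa_0+(\kappa_1-\kappa_0')\e+O(\e^2)$.

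2. A change of path adds residues, which are of the stated form. Let $\gamma=1$. By 1, $\log z_\tau(-\infty)$ is linear in $\tau$. As $\tau\to-\infty$ we have $z_\tau=e^{\tau/6}(e^{\e/3}-1)(1+o(1))$, uniformly for $\e\le0$. Hence $\log z_\tau(-\infty)\equiv\tau/6+\pi i$ modulo $2\pi i$.

For general $\gamma$ we have $j(x)j(\tau)\cE_{\gamma\tau}(\gamma x)=\cE_\tau(x)+r\pi i\e$ with $r\in\Q$. Indeed the second derivatives agree, both sides vanish at $\tau$, and $\eta^4$ has weight 2 up to a root of unity. Therefore
\[
j\cE'_\tau-j'\cE_\tau=j(\tau)\bigl(\log z_{\gamma\tau}(\gamma x)-r\pi i\bigr),
\]
and the first case applies. \qed

Fix a small disc $\Delta$ around $\tau_*$. Put $\cU=X(3)\setminus\Delta$ and $\Res f=\frac1{2\pi i}\oint_{\partial\Delta}f\,dx$. Fix paths over $\cU$ from $\partial\Delta$ to the cusps $x=-\infty$ and $x=0$, for which $j=1$ and $j=x/2\pi i$ respectively.

\begin{Definition}\label{d:eich}{\rm Let $\psi$ be a cusp form of weight 3 on $\cU$. Its {\em Eichler integral} $\cE_\psi$ is the solution of $\cE''=\psi$ such that, at each of these two cusps, $j\cE'-j'\cE$ tends to $r_0\pi i\Res\psi+r_1\Res x\psi$. Here $r_0,r_1$ are the numbers attached to that cusp by Lemma~\ref{l:eich}.}
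\end{Definition}

The map $\psi\mapsto\cE_\psi$ is linear. It sends $\phi_\tau$ to $\cE_\tau$ for $\tau\in\Delta$, and it sends $h''$ to $h$ for $h$ of weight $-1$.

\medskip
We now deform the coordinate $z_\tau$ formally. Let $\cK$ be the ring of holomorphic functions on $\re\tau<0$ which are Laurent series in $e^{\tau/6}$ with finite polar part. Let $R=\cK[[t_1,t_2,\dots]]$, completed for the grading $\deg t_k=k$. We write $I^r$ for the series of order $\ge r$ in the $t_k$, and $\partial_k=\partial/\partial t_k$.

Let $R\{\e\}$ be the ring of Laurent series whose coefficients of $\e^{-k}$ tend to zero as $k\to\infty$. For $w=-1,0,3$ let $\cM_w\subset R\{\e\}$ be the closed $R$-module generated by the forms of weight $w$ (cusp forms if $w=3$) with no pole except at $\tau$. For $h\in\cM_{-1}$ with coefficients in $I$ we put
\begin{equation}\label{eq:z}
\phi=\phi_\tau+h'',\qquad z=z_\tau\, e^{h'}=\exp\cE_\phi' .
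\end{equation}
Then $R\{\e\}=R\{z\}$. We write $[f]_k$ for the coefficient of $z^k$ in $f$, and
\[
D=z\frac{d}{dz}=\frac1\phi\frac d{dx},\qquad D^{-1}f=\sum_{k\ne0}\frac{[f]_k}kz^k .
\]
We have $[f]_0=\Res f\phi$, and in particular $[x]_0=\tau$.

The complement of $\tau$ in $X(3)$ is an affine line, on which $\phi_\tau$ generates the cusp forms of weight 3. Therefore
\begin{equation}\label{eq:mod}
\cM_3=\phi\,\cM_0,\qquad \cM_{-1}=D\cM_0,\qquad [f\,Dg]_0=0\quad(f,g\in\cM_0).
\end{equation}
The module $\cM_0$ has a unique topological basis $1,\vartheta_1,\vartheta_2,\dots$ with $\vartheta_l=z^{-l}+O(z)$. Below, derivatives in the parameters are taken at fixed $z$, unless marked by $|_x$.

\begin{Lemma}\label{l:frame}
There is a unique $h$ for which $x=\tau+\sum t_kz^{-k}+O(z)$. For this $h$ the following hold.
\begin{enumerate}
\item $\partial_kx=k^{-2}D^2\vartheta_k$.
\item For each $l$ there are $u,u_0,u_1,\ldots\in R$ with
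\begin{equation}\label{eq:weak}
Dx\cdot D^{-1}\vartheta_l=u\,Dx+u_0\,\partial_\tau x+\sum_{k\ge1}u_k\,\partial_kx .
\end{equation}
\item $x\cE_\phi'-\cE_\phi=\tau\log z+D^{-1}x$.
\end{enumerate}
\end{Lemma}

\pf A variation $\delta h$ changes $x$, at fixed $z$, by $-Dx\cdot\delta h'=-D\delta h$. The polar part of $D\delta h$ can be prescribed arbitrarily and determines $\delta h$. Successive approximation gives existence and uniqueness, also after specializing the $t_k$ in a ring of formal power series. Since $\partial_kx\in D\cM_{-1}=D^2\cM_0$, we get 1.

The form $\partial_\tau\phi|_x\in\cM_3$ has $\Res=0$, and its product with $x$ has $\Res=1$. Since $\Res\vartheta_l\phi=0$, comparison of principal parts gives $\vartheta_l\phi=c\,\partial_\tau\phi|_x+g''$ with $c\in R$ and $g\in\cM_{-1}$. We integrate in $x$ and multiply by $Dx$ to obtain
\[
Dx\cdot D^{-1}\vartheta_l=u\,Dx-c\,\partial_\tau x+Dg .
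\]
By 1 this proves 2.

In 3 the two sides have the same $D$-derivative, and they agree at $t=0$. The left side has $\partial_k$-derivative $-\partial_kh|_x\in D\cM_0$, whose constant term is zero. \qed

\section{The prepotential of the A-model Yukawa couplings}\label{s:A}

Consider genus zero stable maps to $S$ relative to $E$, of class $\beta$, with contact orders ${\bf k}=(k_1,\dots,k_r)$. Their virtual dimension is $r-1$. The contact points $p_i\in E$ satisfy $\sum k_ip_i\sim\beta|_E$. Hence the image of the virtual class in $E^r$ is a rational multiple $N_\beta({\bf k})$ of the class of a fiber of the map $(p_i)\mapsto\sum k_ip_i$. We put
\[
\cF(\tau,t)=\frac19\sum_{r\ge1}\frac{3^r}{r!}\sum_{\beta,{\bf k}}N_\beta({\bf k})\,e^{\tau\bar H\cdot\beta}\,t_{k_1}\cdots t_{k_r},
\]
and $\cF_k=\partial_k\cF$, $\cF_{kl}=\partial_k\partial_l\cF$. The next theorem determines $\cF$. It is proved in Section~\ref{s:rel}.

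\begin{Theorem}\label{t:rel}
The series of Lemma~\ref{l:frame} are
\begin{equation}\label{eq:rel}
x=\tau+\sum_kt_kz^{-k}+\sum_kk^3\cF_kz^k,\qquad
\vartheta_l=z^{-l}+\sum_kkl^2\cF_{kl}z^k .
\end{equation}
In particular $\cF\in R$.
\end{Theorem}

Let $\varphi=(\varphi_k)_{k\ge1}$ be a sequence in $\End(N_\C)$. For $i=1,2$ we write $\varphi_k=\left(\begin{smallmatrix}t_k&\xi_k\\ \zeta_k&y_k\end{smallmatrix}\right)$ in the basis $v_i,v_i'$, and put
\[
\cG_i(\varphi)=\cG^{\rm I}+\cG^{\rm II},\qquad \cG^{\rm I}=\sum_kk^2y_k\cF_k,\qquad \cG^{\rm II}=\sum_{k,l}kl\,\xi_k\zeta_l\,\cF_{kl}.
\]
Let $\nabla_k$ be the gradient in $\varphi_k$ for the pairing (\ref{eq:pair}).

\begin{Theorem}\label{t:A}
The equations
\begin{equation}\label{eq:crit}
\varphi_k^{(2)}=kp^k\,\nabla_k\cG_1(\varphi^{(1)}),\qquad \varphi_k^{(1)}=kp^k\,\nabla_k\cG_2(\varphi^{(2)})
\end{equation}
have a unique solution in power series in $p$ without constant term, and
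\begin{equation}\label{eq:value}
\Psi=s\tau^2+\cG_1(\varphi^{(1)})+\cG_2(\varphi^{(2)})-\Sigma,\qquad
\Sigma=\sum_k\frac{(\varphi_k^{(1)},\varphi_k^{(2)})}{kp^k}.
\end{equation}
\end{Theorem}

\pf We use the symplectic sum formula \cite{LR,IP}; in the projective case this is \cite{Li}. The relative invariants of $(Y_i,T)$ may be computed algebraically, since in both theories they are obtained from absolute invariants by the same recursion \cite{MP,HLR}.

The formula writes the sum in (\ref{eq:Psi}) as a sum over trees whose vertices belong alternately to $Y_1$ and $Y_2$. A vertex contributes a connected relative invariant of genus zero. An edge of contact order $k$ contributes $kp^k$ times the diagonal of $T$.

A genus zero map to $Y$ lifts to some $S\times\{\pt\}$. Hence the moduli space at a vertex is $(\overline{M}(S/E)\times E')/G$, with the product virtual class. Trees without edges contribute zero, since $\overline M(S/E)$ then has virtual dimension $-1$.

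At a vertex with $r$ edges the degrees of the insertions add up to $2r$. Moreover the vertex and edge tensors are invariant under the automorphisms $(v,v^*)\mapsto(cv,c^{-1}v^*)$ of $\Lambda_\R$. By induction from the leaves, only invariant classes of degree 2 occur on the edges. These are the classes $\omega_Z$.

Let $a,b$ and $a',b'$ be the coordinates on $P_\R$ and $P'_\R$ given by the bases $v,v^*$ and $v',v'^*$. Then
\[
\omega_{\varphi_k}=3\,(t_k\,da\,db+\xi_k\,da'db+\zeta_k\,da\,db'+y_k\,da'db').
\]
The invariant at a vertex is $\frac19N_\beta({\bf k})$ times the integral over $E^r\times E'$ of
\[
\Bigl(\sum k_ida_i\Bigr)\Bigl(\sum k_idb_i\Bigr)\prod_i{\rm ev}_i^*\omega_{\varphi_{k_i}} .
\]
A nonzero term contains either one $y_{k_i}$, with coefficient $3^rk_i^2$, or one product $\xi_{k_i}\zeta_{k_j}$, with coefficient $3^rk_ik_j$. All its other factors are $t$'s. So $\cG_i$ is the generating function of the vertices of type $i$.

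Finally, a sum over trees is the critical value of the vertex functions minus the quadratic form inverse to the edge weights. This is (\ref{eq:value}), and (\ref{eq:crit}) is the equation of the critical point. \qed

\section{Relative invariants and Proof of Theorem~\ref{t:rel}}\label{s:rel}

We denote the right hand sides of (\ref{eq:rel}) by $\hat x$ and $\hat\vartheta_l$. For the moment their coefficients are formal Laurent series in $e^{\tau/6}$. Note that $\partial_k\hat x=k^{-2}D^2\hat\vartheta_k$. Put
\[
a_k=k^2\cF_k,\qquad b_k=\Bigl(k+\sum_jjt_j\partial_j\Bigr)a_k .
\]

\begin{Lemma}\label{l:quad}
$[D\hat x\cdot D^{-1}\hat\vartheta_k\cdot D^{-1}\hat\vartheta_l]_0=b_l\,\partial_\tau a_k+b_k\,\partial_\tau a_l$.
\end{Lemma}

\pf We use the genus zero theory of $(S,E)$ in the form of Fan, Wu and You \cite{FWY}, which allows negative contact orders. Let $1_k$ and $\pt_k$ be insertions of contact order $k$. Let $\psi$ be the cotangent class pulled back from the space of stable maps to $S$. A double bracket denotes the generating series with weights $e^{\tau\bar H\cdot\beta}$ and any number of further insertions $\sum3t_j\pt_j$. Thus
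\[
\lla1_k\rra=3a_k,\qquad \lla1_l,\pt_k\rra=l^2\cF_{kl}.
\]
Put $g_l=3(\hat x-\tau)\hat\vartheta_l$. We claim that
\begin{equation}\label{eq:comb}
k\lla\psi1_k,1_l\rra=[g_l]_k,\qquad \lla1_{-k},1_l\rra=[g_l]_{-k}\qquad(k>0).
\end{equation}

Call a {\em comb} a map with one component contracted to a point of $E$, which carries the first marking, and with relative maps to $S$ attached to it. The contact orders $m_j$ at the nodes add up to the sum of the orders of the markings on the contracted component. We give the comb the multiplicity $\prod m_j$.

For one negative marking, the virtual class is the sum of the combs \cite[\S5]{FWY}. For a marking of order $k>0$, Gathmann's formula \cite{Ga} says that $k\psi$ times the virtual class is the sum of the combs. As \cite{Ga} assumes a very ample divisor, we recall the reason in our case. The $k$-jet at the marking of a local coordinate of $\BP^1$ is a section of the $k$-th power of the cotangent line. Up to a unit, it is the product of the smoothing parameters of those singular divisors of the expanded target beyond which the marking does not lie on a trivial cylinder. Each such parameter cuts out $\prod m_j$ times a product of relative and rubber classes \cite{Li,GV}. A rubber class with several nontrivial components pushes forward to zero. One with a single nontrivial component pushes forward to $[\overline M_{0,r}\times E]$.

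In both cases the remaining insertions come from $E$, so the contracted component must have exactly three special points. For the marking $1_k$ this gives
\begin{align*}
&(k+l)\lla1_{k+l}\rra+\sum_j3t_j(k+j)\lla1_l,\pt_{k+j}\rra\\
&\qquad+\sum_{i+j=k}ij\,\lla1_i\rra\lla1_l,\pt_j\rra .
\end{align*}
For the marking $1_{-k}$ it gives
\[
3t_{k-l}+(l-k)\lla1_{l-k}\rra+\sum_{j>k}3t_j(j-k)\lla1_l,\pt_{j-k}\rra ,
\]
where terms with an index $\le0$ are omitted. This proves (\ref{eq:comb}).

The string equation and the topological recursion relation \cite[\S7]{FWY}, applied to $\lla\psi1_k,\psi1_l,1\rra$, give
\[
\lla\psi1_k,1_l\rra+\lla1_k,\psi1_l\rra=\sum_\delta\lla1_k,\delta\rra\lla\delta^\vee,1_l\rra .
\]
Here $\delta$ and $\delta^\vee$ run over dual bases of $H^*(S)\oplus\bigoplus_{j\ne0}H^*(E)_j$, and the order $j$ is dual to the order $-j$. By dimension, only $\delta\in H^2(S)$ and the pairs $\{\delta,\delta^\vee\}=\{\pt_j,1_{-j}\}$ with $j>0$ contribute. By the divisor equation and $G$-invariance, $H^2(S)$ contributes $3(b_l\partial_\tau a_k+b_k\partial_\tau a_l)$. By (\ref{eq:comb}),
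\[
\lla\psi1_k,1_l\rra-\sum_{j>0}\lla1_k,\pt_j\rra\lla1_{-j},1_l\rra=-[g_l\,D^{-1}\hat\vartheta_k]_0 .
\]
Adding the same expression with $k$ and $l$ exchanged, we get
\[
-3\bigl[(\hat x-\tau)\,D(D^{-1}\hat\vartheta_k\cdot D^{-1}\hat\vartheta_l)\bigr]_0=3(b_l\partial_\tau a_k+b_k\partial_\tau a_l).
\]
Integration by parts finishes the proof. \qed

\begin{Corollary}\label{c:flow}
There are derivations $\delta_l=\sum_kc_{lk}\partial_k-b_l\partial_\tau$ with
\[
\delta_l\hat x=D\hat x\cdot(D^{-1}\hat\vartheta_l+\partial_\tau a_l).
\]
\end{Corollary}

\pf Directly from the definitions,
\[
[D\hat x\,D^{-1}\hat\vartheta_k]_0=-b_k,\qquad [\partial_\tau\hat x\,D^{-1}\hat\vartheta_k]_0=-\partial_\tau a_k,\qquad [\partial_j\hat x\,D^{-1}\hat\vartheta_k]_0=0 .
\]
Choose the $c_{lk}$ so that the difference $f$ of the two sides has no polar part. Then $[f]_0=0$, and Lemma~\ref{l:quad} gives $[fD^{-1}\hat\vartheta_k]_0=0$ for all $k$. Hence $f=0$. \qed

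\noindent{\it Proof of Theorem~\ref{t:rel}.} First let $t=0$. By Proposition~\ref{p:one} in the Appendix, $x=\hat x(z)$ satisfies $d\log z=\phi_\tau dx$. In particular $8\cF_2=-\kappa_0\cF_1^2$. Lemma~\ref{l:quad} with $k=l=1$ says $8\cF_2=\cF_1\partial_\tau\cF_1$. By (\ref{eq:kappa}), $\eta^4\cF_1$ is constant, and by Proposition~\ref{p:one} the constant is 3. So $\hat x\equiv x$ modulo $I$.

Suppose that $\hat x\equiv x$ modulo $I^{r+1}$. Then the series $f_l=D^{-1}(\hat\vartheta_l-\vartheta_l)$ are $O(z)$ and have coefficients in $I^r$. We show by induction on $l$ that they vanish modulo $I^{r+1}$.

By Corollary~\ref{c:flow}, $\hat x$ satisfies a relation of the form (\ref{eq:weak}), say with coefficients $\hat u,\hat u_k$. The orders of the poles at $t=0$ show that $u_k,\hat u_k\in I$ for $k\ge l$. We subtract the two relations and use the hypothesis on $f_k$ for $k<l$. Modulo $I^{r+1}$ we get
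\[
Dx\cdot f_l\equiv(\hat u-u)Dx+(\hat u_0-u_0)\partial_\tau x+\sum_k(\hat u_k-u_k)\partial_kx .
\]
The left side is $O(z^2)$ modulo $I^{r+1}$. At $t=0$ the series $Dx$, $\partial_\tau x$, $\partial_kx$ begin with unit multiples of $z$, $1$, $z^{-k}$. So they are independent modulo $O(z^2)$, and all coefficients on the right vanish modulo $I^{r+1}$. Hence $f_l\equiv0$.

It follows that $\partial_l\hat x\equiv\partial_lx$ modulo $I^{r+1}$ for all $l$, and so $\hat x\equiv x$ modulo $I^{r+2}$. \qed

\section{The mirror family}\label{s:W}

We now take $\Lambda=N\oplus N=N\otimes\Z^2$, with the Hesse splittings $P_i=v_i\otimes\Z^2$, $P_i'=v_i'\otimes\Z^2$. The symmetric form
\[
Q=\begin{pmatrix}3n&-mn\\-mn&3m\end{pmatrix},\qquad \det Q=mn\nu\neq0,
\]
satisfies $Q(v_i,v_i')=0$. Its tensor product with the determinant on $\Z^2$ is an alternating form $\omega$ on $\Lambda$. It spans the forms allowed in Lemma~\ref{l:top}.

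If $Z\in\End(N_\C)$ has invertible real part, it defines a complex torus
\[
A_Z=N_\C/(2\pi iN+ZN)=\Lambda_\C/(\Phi_Z+\Lambda).
\]
The plane $\Phi_Z\subset\Lambda_\C$ is Lagrangian for $\omega$ exactly when $Z$ is self-adjoint for $Q$.

Let $\Gamma(3)$ act on $P_i$ in the standard way and trivially on $P_i'$. This preserves $\Lambda$. For $E'=\C/(2\pi i\Z+\tau\Z)$, the fibration $Y_i\to X(3)$ has this monodromy, and its period matrix is $Z=xe_i+\tau(1-e_i)$. The fibers of $Y_1$ and $Y_2$ at $x=\tau$ are both $A_{\tau\cdot1}$. Gluing them, we obtain
\[
W_0=Y_1\cup Y_2\longrightarrow C_0=X(3)\cup X(3).
\]

\begin{Proposition}\label{p:W}
There is a deformation ${\cal W}\to{\cal C}\to\cB$ of $W_0\to C_0$ over a smooth surface germ $\cB$ with the following properties. The smoothing parameter of the node is a coordinate on $\cB$, and on its zero locus $\tau$ is a coordinate. The other fibers $W$ are smooth and simply connected, with $K_W\simeq\cO_W$, $b_2=2$ and $b_3=6$.
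\end{Proposition}

\pf With its eight cusps, $C_0$ is a point of the 5-dimensional space $\overline M_{0,8}$. The local system $\Lambda$ extends to the universal curve near $C_0$, outside the marked points. Let ${\cal H}$ be the canonical extension of $\Lambda\otimes\cO$.

On each component of $C_0$ the planes $\Phi_Z$ form a Lagrangian subbundle $\Phi\simeq\lambda\oplus\cO$ of ${\cal H}$. Let $\cB$ be the germ of the space of pairs consisting of a marked curve and a Lagrangian subbundle of ${\cal H}$ on it. Such a subbundle is a section of a Grassmann bundle, with normal bundle $\Sym^2\Phi^*$ of rank 3 and degree $-6$. The usual deformation estimate (cf.\ \cite[II.1.7]{Ko}) gives $\dim\cB\ge5+\chi(\Sym^2\Phi^*)=2$.

Consider a tangent vector which does not smooth the node. On each component $\Sym^2\Phi^*=\lambda^{-2}\oplus\lambda^{-1}\oplus\cO$. A change of the cross ratio of the four cusps is obstructed, because the Kodaira-Spencer map $T(-\mbox{cusps})\to\lambda^{-2}$ is an isomorphism. There remain the motion of the node and the constant sections of $\cO$. On the $i$-th component they change the value of $Z$ at the node by multiples of $e_i$ and of $1-e_i$ respectively. The two changes must agree, so they are scalar. These tangent vectors therefore form a line, along which $\tau$ varies. This proves the assertions on $\cB$.

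Outside the marked points we obtain a family of complex tori. Near the cusp $x=-\infty$ we have
\[
Z=(\log q)\,v_i\otimes v_i^*+(\mbox{holomorphic}),
\]
where $q$ is a local coordinate. We fill in a fiber by Mumford's construction \cite{Mu}. Take the smooth toric 3-fold whose cones are spanned by consecutive vectors $(kv_i,1)\in N\oplus\Z$, $k\in\Z$. Over a small $q$-disc, the group $\exp(ZN)$ acts on it freely and properly, and the fibers of the quotient are compact. Indeed $v\in N$ shifts the chain by $v_i^*(v)$, and $v_i'$ acts on the factor $(N/\Z v_i)\otimes\C^*$ by a number of modulus $\ne1$. The special fiber is irreducible, since $v_i^*$ is primitive.

The other cusps are equivalent to this one under the action of $SL_2(\Z)$ on $N\otimes\Z^2$. Over $C_0$ the construction gives back $W_0$. So $W$ is diffeomorphic to the fiber sum of $Y_1$ and $Y_2$, and Lemma~\ref{l:top} gives its topology.

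Let $w_1,w_2$ be the standard coordinates on $N_\C$. The form $dq\wedge dw_1\wedge dw_2$ has no zero or pole on the toric 3-fold. Hence the relative canonical bundle of ${\cal W}/\cB$ is the pull-back of $\omega_{{\cal C}/\cB}\otimes\det\Phi$. This has degree zero on both components of $C_0$, so it is trivial. \qed

\noindent{\it Proof of Corollary~\ref{c:nonK}.} Every class in $H^2(W,\R)$ restricts to a multiple of $\omega$ on a fiber $A$, and $\int_A\omega^2=2\det Q$. If $mn\nu<0$, no class has positive square on $A$, so $W$ is not K\"ahler.

If $0<mn<9$, then $Q$ is definite, and the $Y_i$ carry ample line bundles with the same Chern class on $A=Y_1\cap Y_2$. The map $\Pic^0Y_1\times\Pic^0Y_2\to\Pic^0A$ is an isogeny, so these bundles can be glued. By the same fact and $H^2(\cO_{Y_i})=0$, we have $H^2(\cO_{W_0})=0$. Hence line bundles on $W_0$ extend to ${\cal W}$, and $W$ is projective.

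Since $W$ has a section, $\pm F$ are the only primitive classes of square zero in $H^2(W,\Z)$. For $n=1$ the form $\omega$ is primitive. So the numbers $\xi^2F$ with $\xi\in H^2(W,\Z)$ are divisible by $2m(9-m)$, and they are not all zero. This gives infinitely many cohomology rings. The last assertion follows from Theorem~\ref{t:main} and the end of Section~\ref{s:twisted}. \qed

\section{The prepotential of the B-model Yukawa couplings}\label{s:B}

In this section we prove Theorem~\ref{t:main} for the family of Proposition~\ref{p:W}, centered at $\tau_*$. On the $i$-th side of the node we write
\[
Z=\begin{pmatrix}x&\xi\\ \zeta&y\end{pmatrix}
\]
in the basis $v_i,v_i'$. The monodromy $\gamma\in\Gamma(3)$ acts by
\[
(x,\xi,\zeta,y)\longmapsto(\gamma x,\ \xi/j,\ \zeta/j,\ y-\xi\zeta j'/j).
\]
So $x$ defines a holomorphic map to $X(3)$ which is close to the identity, and we use it to identify this side with $\cU$.

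We normalize the 3-form by $\pm\Omega=\phi\,dx\wedge dw_1\wedge dw_2$ and $\Res\phi=1$, with opposite signs on the two sides. Then $\phi$ is a cusp form of weight 3 on $\cU$, and $\xi,\zeta$ are forms of weight $-1$. The product $\rho=\xi\zeta\phi$ has weight 1. It follows that
\[
\tilde y=y+\rho'/\phi
\]
is invariant under $\Gamma(3)$, and so is a holomorphic function on $\cU$.

On the $i$-th side put $z_i=\exp\cE_\phi'$. A generator of $\omega_{{\cal C}/\cB}$ with residue 1 equals $du_1/u_1=-du_2/u_2$ in suitable coordinates at the node. The quotients $z_i/u_i$ are units on $\cB$. So $z_1,z_2$ are also coordinates at the node, and $p=z_1z_2$ is a smoothing parameter. We expand
\begin{equation}\label{eq:laurent}
Z=Z_0+\sum_k\varphi_k^{(1)}z_1^{-k}+\sum_k\varphi_k^{(2)}z_2^{-k},
\end{equation}
where the $\varphi_k^{(i)}$ are holomorphic on $\cB$ and divisible by $p^k$.

By Cauchy's theorem on $\cU$ we have $\Res\xi\phi=\Res\zeta\phi=0$. Thus $Z_0$ commutes with $e_1$ and $e_2$, and is a scalar $\tau$. The functions $\tau,p$ are coordinates on $\cB$.

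\begin{Proposition}\label{p:crit}
The coefficients in $(\ref{eq:laurent})$ solve the equations $(\ref{eq:crit})$.
\end{Proposition}

\pf We work on one side, drop the index $i$, and expand in powers of $p$. We must show that $[Z]_k=k\nabla_k\cG$ for $k>0$.

Each coefficient in these expansions is meromorphic at $x=\tau$. Since $\Res\phi=1$ and $\Res x\phi=\tau$, the pair $\phi,z$ has the form (\ref{eq:z}). So Theorem~\ref{t:rel} applies with $t_k=[x]_{-k}$. It gives $[x]_k=k^3\cF_k=k\,\partial\cG/\partial y_k$.

By (\ref{eq:mod}) we have $\xi=-\sum_l\xi_lD\vartheta_l/l$. Hence
\[
[\xi]_k=-\sum_lk^2l\,\xi_l\cF_{kl}=-k\,\partial\cG/\partial\zeta_k ,
\]
and similarly for $\zeta$.

Let $\partial$ be $\partial_\tau$ or one of the $\partial_k$. The series $\partial\vartheta_l|_x=\partial\vartheta_l-\phi\,\partial x\,D\vartheta_l$ lies in $\cM_0$. By (\ref{eq:mod}) this gives
\[
[\phi\,\partial x\,D\vartheta_l\,D\vartheta_j]_0=[\partial\vartheta_l\,D\vartheta_j]_0=-j^2l^2\,\partial\cF_{jl},
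\]
and therefore
\begin{equation}\label{eq:rho}
[\rho\,\partial x]_0=-\partial\cG^{\rm II}.
\end{equation}
Since $\tilde y=y+D\rho$ lies in $\cM_0$, we get
\[
[y\,D\vartheta_k]_0=[\rho\,D^2\vartheta_k]_0=k^2[\rho\,\partial_kx]_0=-k^2\partial_k\cG^{\rm II}.
\]
By (\ref{eq:rel}) the left side is $-k[y]_k+k^2\partial_k\cG^{\rm I}$. So $[y]_k=k\,\partial_k\cG$. These are the four entries of $k\nabla_k\cG$. \qed

Let $\Psi^\circ=\Psi-s\tau^2$. As (\ref{eq:value}) is a critical value, we obtain
\begin{equation}\label{eq:der}
\Psi_s=[\det Z]_0,\qquad \Psi^\circ_\tau=\partial_\tau\cG_1+\partial_\tau\cG_2 .
\end{equation}
The first identity shows that $\Psi$ converges.

Next we integrate $\Omega$ over chains on one side. With $\psi=\tilde y\phi$, the functions
\[
\Pi_1=\cE'_\phi,\qquad \Pi_x=x\Pi_1-\cE_\phi,\qquad \Pi_y=\cE'_\psi-\rho,\qquad \Pi_{\det Z}=x\Pi_y-\cE_\psi
\]
satisfy $D\Pi_f=f$.

\begin{Lemma}\label{l:const}
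We have $\Pi_f=[f]_0\log z+D^{-1}f+c_f$, where
\[
c_1=c_x=0,\qquad c_y=\partial_\tau\cG,\qquad c_{\det Z}=\tau\,\partial_\tau\cG+\Sigma-2\cG .
\]
\end{Lemma}

\pf The first two constants vanish by the definition of $z$ and by Lemma~\ref{l:frame}. Corollary~\ref{c:flow} says that $\delta_l\log z|_x=-D^{-1}\vartheta_l-\partial_\tau a_l$. Hence $\delta_l\phi|_x=-\vartheta_l\phi$. Since the Eichler integral is linear,
\[
\cE'_{\vartheta_l\phi}=D^{-1}\vartheta_l+\partial_\tau a_l,\qquad \cE_{\vartheta_l\phi}=-\delta_l\cE_\phi|_x=\delta_l\Pi_x .
\]
The last expression has constant term zero.

Now $\tilde y=\tau+\sum_l(y_l-l[\rho]_{-l})\vartheta_l$ and $\partial_\tau x=1+\sum_ll\,\partial_\tau a_l\,z^l$. Using (\ref{eq:rho}) we find
\[
c_y=\sum_l(y_l-l[\rho]_{-l})\,\partial_\tau a_l-[\rho]_0=\partial_\tau\cG^{\rm I}-[\rho\,\partial_\tau x]_0=\partial_\tau\cG .
\]
In the same way $c_{\det Z}=\tau c_y+[xD^{-1}y]_0$. By Proposition~\ref{p:crit},
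\[
[xD^{-1}y]_0=\sum_kt_k\partial_k\cG-\cG^{\rm I},\qquad
\Sigma=\sum_k(\varphi_k,\nabla_k\cG)=\sum_kt_k\partial_k\cG+\cG^{\rm I}+2\cG^{\rm II}.
\]
This gives the last constant. \qed

\noindent{\it Proof of Theorem~\ref{t:main}.} Up to sign, the periods of $dw_1\wedge dw_2$ on $A_Z$ are the minors of the matrix $(2\pi i\cdot 1,\ Z)$. Let $\sigma_0,\sigma_1,\sigma_2\in\wedge^2\Lambda$ be the classes with periods
\[
(2\pi i)^2,\qquad 2\pi i\tr Z,\qquad \det Z .
\]
Here $\sigma_0$ and $\sigma_2$ are the 2-tori spanned by the two summands of $N\oplus N$. Moving the three classes around the neck, we obtain three {\em tubes}. By (\ref{eq:der}) their periods are
\[
(2\pi i)^3,\qquad 2(2\pi i)^2\tau,\qquad 2\pi i\,\Psi_s .
\]

Three more cycles pass through the neck. On one side, take the vanishing circle in $P_i$ of one of the cusps $-\infty$, $0$, and multiply it by one of the two basic circles in $P_i'$. This 2-torus collapses in the singular fiber, so along a path from the cusp it sweeps out a 3-chain. Up to rational factors, the integrals of $\Omega$ over the two chains are
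\[
(2\pi i)^2\int j\phi\,dx,\qquad 2\pi i\int(jy-j'\xi\zeta)\phi\,dx=2\pi i\Bigl(\int j\psi\,dx-j\rho\Bigr).
\]
The constants in Definition~\ref{d:eich} add rational multiples of periods of tubes, since $\Res\psi=\tau$ and $\Res x\psi=[\det Z]_0$. Hence
\[
(2\pi i)^2\Pi_1,\qquad 2\pi i(\Pi_x+\Pi_y),\qquad \Pi_{\det Z}
\]
are integrals of $\pm\Omega$ over rational chains, whose boundaries are $\sigma_0,\sigma_1,\sigma_2$ in a fiber over the neck.

We join the chains of the two sides. The terms $D^{-1}f$ of Lemma~\ref{l:const} cancel, and $\log z_1+\log z_2=s$. By (\ref{eq:value}) and (\ref{eq:der}) the periods of the three cycles are
\[
(2\pi i)^2s,\qquad 2\pi i(2\tau s+\Psi^\circ_\tau)=2\pi i\,\Psi_\tau,
\]
\[
s\Psi_s+\tau\Psi_\tau^\circ-2\Psi^\circ=s\Psi_s+\tau\Psi_\tau-2\Psi .
\]
The six periods are linearly independent functions and $b_3=6$, so the cycles form a basis. The torus $\sigma_2$ collapses at the cusp $0$ on both sides. It sweeps out an integral cycle which meets the tube over $\sigma_0$ once, so this tube is primitive. This proves 1.

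By type, $\int\Omega\wedge\partial_\tau\Omega=\int\Omega\wedge\partial_s\Omega=0$. The terms of order $p^0$ of the periods are multiples of the entries of
\[
{\bf v}=(1,s)\otimes(1,\tau,\tau^2)\in\C^2\otimes\Sym^2\C^2 .
\]
The bivectors ${\bf v}\wedge{\bf v}_\tau$ and ${\bf v}\wedge{\bf v}_s$ span the irreducible $SL_2\times SL_2$-submodules of dimensions 9 and 5 in the 15-dimensional exterior square. So the two equations determine the intersection form up to a scalar. They hold for the standard form, which pairs the periods listed in 1 as first with sixth, second with fourth, and third with fifth. The third and fifth cycles have intersection number $\pm\,\sigma_0\cdot\sigma_2=\pm1$, so the scalar is $\pm1$. Assertion 2 follows by differentiating the periods. \qed

\section{The Gross--Pavanelli conjecture}\label{s:GP}

We recall the following from \cite[\S6]{GPo} (see also \cite[\S2]{HT}). A general $(1,8)$-polarized abelian surface $A\subset\BP^7$ lies on an irreducible intersection $V_{8,w}$ of four quadrics with 64 nodes. There is a small resolution $V=V^1_{8,w}$ on which $A$ is a fiber of a morphism to $\BP^1$. The nef cone of $V$ is spanned by $[A]$ and the hyperplane class. The group $\Z_8\times\Z_8$ acts on the smooth fibers as the kernel of the polarization.

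Let $m=n=1$. Then $\omega$ has type $(1,8)$, and it has degree 3 on $E$ and degree 24 on $E'$.

\begin{Proposition}\label{p:GP}
A very general member of the family $W_{1,1}$ is isomorphic to some $V^1_{8,w}$.
\end{Proposition}

\pf Let $L'$ be a line bundle of degree 24 on $E'$. The obstruction to descending $\cO_S(H)\boxtimes L'$ to $Y_i$ is a commutator pairing on $G$. It can be computed on $E\times E'$, and it vanishes because $\omega$ is integral on $\Lambda$. As in Section~\ref{s:W}, the descended bundles can be chosen to glue, and they extend to a line bundle $L$ on ${\cal W}$.

On $W_0$ the bundle $L$ is nef, and $L^3=2\cdot3\cdot24/9=16$. So on a very general $W$ it is nef of degree 16, and $L+2F$ is ample.

For $j=1,2$ we have $H^*(S,jH-F)=H^*(\BP^2,\cO(j-3))=0$, so $H^*(Y_i,jL-F)=0$. Let $F$ be a general fiber of $Y_1$. The restriction sequence from $W_0$ to $Y_1$ gives $H^*(W_0,jL-F)=0$. By semicontinuity,
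\[
H^0(W,jL)\simeq H^0(A,jL)\qquad(j=1,2)
\]
for the fibers $A$ of $W$. Thus $|L|$ maps $W$ into $\BP^7$, and every quadric containing the image of $A$ contains the image of $W$.

Near the node we have $Z=\tau+3\eta^{-4}(z_1e_1+z_2e_2)+\cdots$. Since $1,e_1,e_2$ are independent, $\tau,z_1,z_2$ are local coordinates on the Siegel space. So a very general $W$ has a fiber $A$ which is general in moduli, and we get a rational map $W\dashrightarrow V_{8,w}$. It is dominant, because the nearby fibers are embedded and vary in moduli. It is birational, because $L$ is nef and $L^3=16=\deg V_{8,w}$.

The induced map $W\dashrightarrow V$ is an isomorphism in codimension one, since both canonical bundles are trivial. The system $|L|$ has no fixed component: it is free on $A$, all fibers are irreducible, and $H^0(L-F)=0$. So the map sends the ample class $L+2F$ to an ample class, and it is an isomorphism. \qed

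\noindent{\it Proof of Theorem~\ref{t:GP}.} We have $Qv_i=v_i^*$. So $1\oplus Q$ identifies $N\oplus N$, with its form $\omega$ and its splittings, with the sublattice $P_1+P_2$ of $N\oplus N^*$. The projective smoothing $V$ of $Y_1\cup Y_2$ is their symplectic sum, which is $\widetilde M_{1,1}$. Hence, for $\Gamma\subset\Z_8\times\Z_8$, the A-model prepotential of $V/\Gamma$ is $8\Psi/|\Gamma|$.

The kernel of the polarization is a product $\Gamma_a\times\Gamma_b$ of two groups $\Z_8$, generated by $v_i'/8$ in the first and in the second summand of $N\oplus N$. These points are fixed by the monodromy, and translation by them is a free action on ${\cal W}$.

Let $\Gamma=\Gamma'\times\Gamma''$, with $\Gamma'\in\{1,\Gamma_a\}$ and $\Gamma''\in\{1,\Gamma_b\}$. This group fixes $\Omega$ and its derivatives, so it acts trivially on $H^3$. The tube over $\sigma_0$ covers a 3-torus in $V/\Gamma$ with degree $|\Gamma'|$, and that torus is primitive by the same argument as before. So the normalized form on $V/\Gamma$ is $|\Gamma'|\Omega$. Its Yukawa couplings are those of $V$ multiplied by $|\Gamma'|^2/|\Gamma|$. Therefore 1 and 2 of Theorem~\ref{t:main} hold for $V/\Gamma$ with the prepotential $\Psi\,|\Gamma'|/|\Gamma''|$. The four cases are listed in Table 1. \qed

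\begin{center}
Table 1.
\[
\begin{array}{c|c|c}
\mbox{family}&\mbox{prepotential}&\mbox{mirror to}\\ \hline
V/\Gamma_a&8\Psi&V\\
V&\Psi&V/\Z_8\\
V/(\Z_8\times\Z_8)&\Psi&V/\Z_8\\
V/\Gamma_b&\Psi/8&V/(\Z_8\times\Z_8)
\end{array}
\]
\end{center}

\begin{Example}{\rm We have $\kappa_0=E_2/6$ and $\kappa_1=E_2^2/48-5E_4/432$. At $t=0$, Theorem~\ref{t:rel} gives
\[
\cF_1=\frac3{\eta^4},\qquad \cF_2=-\frac{3E_2}{16\,\eta^8},\qquad \cF_{11}=\frac{E_4-E_2^2}{32\,\eta^8}.
\]
With $U=e^\tau$, the series $3U^{1/6}\cF_1=9+36U+126U^2+\cdots$ is the series $B$ of \cite{HSS}. Theorem~\ref{t:A} gives
\[
\Psi=s\tau^2+\nu\Bigl(\frac p{\eta^8}+\frac{\nu E_2^2+mnE_4}{72\,\eta^{16}}\,p^2+\cdots\Bigr).
\]
For $V$ we have $L=J+F/3$. The instanton numbers of $L$-degree $0,1,2$ are then $64$, $512$, $2816$ in degree one over the base, and $0$, $0$, $4096$ in degree two. Here 64 is the number of exceptional curves, and 512 is the number of lines on a general intersection of four quadrics. The series $64\prod(1-U^k)^{-8}$ in degree one is the one predicted in \cite{HT}.}
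\end{Example}

\section{Appendix: The one-point invariants}

\begin{Proposition}\label{p:one}
At $t=0$, the series $x=\hat x(z)$ satisfies $d\log z=\phi_\tau\,dx$, and $\cF_1=3e^{-\tau/6}(1+O(e^\tau))$.
\end{Proposition}

\pf Let $n_\beta$ be the genus zero Gromov--Witten invariant of the total space of $K_S=\cO(-F)$, and let $k=F\cdot\beta>0$. Since $E$ is nef, the theorem of van Garrel, Graber and Ruddat \cite{vGGR} gives $\langle1_k\rangle_\beta=(-1)^{k-1}k\,n_\beta$. With $z=-e^{\sigma+\tau/6}$ we therefore have
\[
3\hat x=3\tau-\sum_\beta k^2n_\beta\,e^{\tau H\cdot\beta+k\sigma}.
\]
Consider the $H^*(S)$-valued series
\[
{\cal I}=\sum_{j,k\ge0}\frac{(1+3H+F)_{3j+k}\,(-1)^k(F)_k}{(1+H)_j^3\,(1+F)_k^2}\,u^{j+H}w^{k+F}.
\]
The mirror theorem for the bundle $\cO(3,1)\oplus\cO(0,-1)$ on $\BP^2\times\BP^1$ \cite{Gi,CCIT} states that
\[
{\cal I}=\varpi_0(u)\,e^{\tau H+\sigma F}\Bigl(1-\sum_\beta k\,n_\beta\,e^{\tau H\cdot\beta+k\sigma}\,[\pt]\Bigr),
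\]
where the terms in $H^2(S)$ define $\tau$ and $\sigma$. By (\ref{eq:hesse}), $\tau=x(u)$ does not depend on $w$. Hence
\[
w\partial_w{\cal I}=\varpi_0(u)\,(w\partial_w\sigma)\,(F+3\hat x\,[\pt]).
\]
On the other hand $F^2=0$, and the binomial theorem gives, with $\tilde u=u/(1+w)^3$,
\[
w\partial_w{\cal I}=F\sum_{j,k}\frac{(1+3H)_{3j+k}}{(1+H)_j^3\,k!}\,u^{j+H}(-w)^k
=\frac{\varpi_0(\tilde u)}{1+w}\,\bigl(F+3x(\tilde u)[\pt]\bigr).
\]
So $\hat x=x(\tilde u)$, that is, $\alpha(\hat x)=(1+w)\alpha(\tau)$. Moreover
\[
d\log z=d\sigma=\frac{\varpi_0(\tilde u)}{(1+w)\varpi_0(u)}\,\frac{dw}w=\phi_\tau(\hat x)\,d\hat x .
\]
For $u\to0$ we have $e^\sigma=w/(1+w)$ and $\hat x-\tau=-3\log(1+w)$. This gives the leading term of $\cF_1$. \qed

\end{document}
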